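\documentclass[12pt]{article}
\title{On the structure of morphisms admitting a simultaneous resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm,amscd}

\def\0{{\mathcal O}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\fb{{\mathfrak b}}
\def\fc{{\mathfrak c}}
\def\fn{{\mathfrak n}}
\def\fa{{\mathfrak a}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\V{{\mathcal V}}
\def\C{{\mathbf C}}
\def\ad{\mathrm{ad}}
\def\Spec{\mathrm{Spec}}

\begin{document}
\maketitle

\begin{center}
{\bf Introduction}
\end{center}

Let $f: M \to B$ be a flat morphism of complex manifolds with reduced fibres. A {\em simultaneous resolution} of $f$ (cf.\ [Br], [Sl]) is a commutative diagram
$$\begin{CD}
\tilde{M} @>>> M \\
@VVV @VV{f}V \\
B' @>>> B
\end{CD}$$
in which $B' \to B$ is finite and surjective, $\tilde{M} \to B'$ is smooth, $\tilde{M} \to M$ is proper, and each fibre of $\tilde{M}$ is a resolution of the corresponding fibre of $f$, isomorphic over the regular locus. We take $B'$ normal and of pure dimension. We also assume that the critical values of $f$ lie in a nowhere dense analytic subset $D \subset B$. Locally on $M$ this is automatic when $f$ is algebraic or $B$ is a curve.

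The basic example is due to Grothendieck. The adjoint quotient $\g \to \h/W$ of a semisimple complex Lie algebra has a simultaneous resolution over $\h$. So does its restriction $S \to \h/W$ to the Slodowy slice at any nilpotent element. Further examples are obtained by a base change and by multiplying with a manifold.

In this article we prove that there are no others. The main result (Main Theorem) says that, if $f$ has a simultaneous resolution, then near every point
$$M \cong (S \times_{\h/W} B) \times \C^k$$
over $B$, for some $\g$, $S$, $k$ and some map $B \to \h/W$. Moreover the given resolution is the pull-back of Grothendieck's. No symplectic form and no $\C^*$-action is assumed. Both are consequences of the theorem.

In relative dimension $2$ this is the theorem of Brieskorn and Grothendieck [Br]. In higher dimension it was known that isolated hypersurface singularities cannot occur ([KM], 4.27). The closest earlier results on non-isolated singularities concern symplectic varieties. Lehn, Namikawa and Sorger [LNS] showed that most Slodowy slices are universal Poisson deformations. Namikawa [Na 1] proved that a singular homogeneous complete intersection with symplectic singularities and a homogeneous symplectic form is a nilpotent variety. Yamagishi [Yg] classified conical symplectic hypersurfaces of dimension $4$. There the Poisson bracket is available from the start. Here the Lie algebra has to be built from the resolution alone.

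For a single function the result is an explicit list (Corollary 2). A function with a critical point and a simultaneous resolution depends on $3$, $5$ or $7$ variables. It is an ADE polynomial, a member of one infinite series, or one polynomial attached to $G_2$. The same list applies to the symplectic hypersurfaces studied in [LNSV] (Corollary 3).

The proof has three steps. First we read off $\g$ from the singularities of codimension $2$ in a fibre and obtain local maps to $\g$ (Theorem 1). Next we glue these maps into a Higgs bundle and extend it over the deeper singularities, which gives one map $M \to \g$ (Theorem 2). Finally we prove in {\bf 6} that this map is transversal to the adjoint orbits.

The folding of Dynkin diagrams by monodromy follows [Sl] and [Na 3]. The gluing uses the regular centralizers, as in [DG] and [Ng]. The extension rests on a form of Horrocks' splitting criterion [Ho], which we derive from Auslander's rigidity of Tor [Au] by the argument of Jothilingam [Jo].
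\vspace{0.2cm}

{\bf 1}. We fix notation and reduce the problem to a one-parameter family.

(1.1) Let $\g$ be a semisimple Lie algebra of rank $r$, possibly zero, with adjoint group $G$ and flag variety $\mathcal{B}$. Put $\fc := \h/W$. Let $\chi = (\chi_1, ..., \chi_r): \g \to \fc$ be the adjoint quotient and $N := \chi^{-1}(0)$. Put
$$\tilde{\g} := \{(v, \fb) \in \g \times \mathcal{B};\ v \in \fb\}.$$
It is smooth over $\h = \fb/\fn$, with central fibre $\tilde{N}$. We use the following facts ([Ko], [Sl], [CG]).

The map $\chi$ is flat with normal fibres, and it is smooth exactly at the regular elements. It has the Kostant section $\kappa: \fc \to \g_{reg}$, and the induced map $G \times \fc \to \g_{reg}$ is smooth and surjective. The gradients $\nabla\chi_i(v)$ form a basis of the centralizer of a regular element $v$. The centralizer in $G$ of a regular nilpotent element is a vector group. The map $\tilde{\g} \to \g \times_{\fc} \h$ is an isomorphism over $\g_{reg}$.

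For a simple root $\alpha_i$ let $\mathcal{L}_i$ be the line bundle on $\tilde{\g}$ whose fibre is the $\alpha_i$-component of $\fn/[\fn, \fn]$. On $\tilde{N}$ the component of $v$ defines a section $s_i$ of $\mathcal{L}_i$, with smooth zero divisor $D_i$. A point $(v, \fb)$ lies on $D_i$ if and only if the line of type $i$ through $\fb$ is contained in the Springer fibre $\mathcal{B}_v$.

Let $S$ be the Slodowy slice at a nilpotent element $e$, and $\tilde{S} \subset \tilde{\g}$ its inverse image. We denote their central fibres by $S_0$ and $\tilde{S}_0$. The map $G \times S \to \g$ is smooth and $\dim S_0 = 2\dim \mathcal{B}_e$.

(1.2) Let $f$ have a simultaneous resolution, and let $d$ be its relative dimension. Fix $x \in M$ and a point $0 \in B'$ over $0 := f(x)$. We replace $M$, $B$ and $B'$ by small Stein neighbourhoods whenever necessary.

Choose a map $(\Delta, 0) \to (B', 0)$ from a disc with coordinate $t$, such that the image of $\Delta - \{0\}$ in $B$ avoids $D$. We replace $f$ by $f \times id_{\Delta}$ and the map from the disc by its graph. The theorem for $f \times id_{\Delta}$ implies the theorem for $f$ by setting $t = 0$. So we may assume that $\Delta$ is a submanifold of $B$. Put
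$$X := f^{-1}(0), \quad \X := f^{-1}(\Delta) \subset M, \quad \Y := \tilde{M} \times_{B'} \Delta.$$
Let $\pi: \Y \to \X$ be the natural map and $Y \subset \Y$ the central fibre.
\vspace{0.2cm}

{\bf Lemma}. {\em Both $\X$ and $X$ are normal complete intersections with rational singularities, and $\Y$ and $Y$ are crepant resolutions of them. The map $Y \to X$ is semismall: the locus where its fibres have dimension $\geq m$ has codimension $\geq 2m$.}

{\em Proof}. Since $f$ is flat, $\X$ and $X$ are complete intersections. The singular locus of $\X$ is contained in $\mathrm{Sing}(X)$, so $\X$ is normal. The exceptional locus of $\pi$ is nowhere dense in $Y$. Hence $\pi$ is small and $K_{\Y} = \pi^*K_{\X}$. The Grauert-Riemenschneider theorem gives $R\pi_*\0_{\Y} = \0_{\X}$. Restricting to $t = 0$ we get $R\pi_*\0_Y = \0_X$ and $K_Y = \pi^*K_X$.

Nearby cycles commute with proper direct images. Thus $R\pi_*\mathbf{Q}_Y[d]$ is the complex of nearby cycles of $\X \to \Delta$, which is perverse ([Di], 5.2). The support condition for this complex is semismallness. Q.E.D.
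\vspace{0.2cm}

(1.3) By [Re] and generic smoothness, there is an analytic subset $Z \subset X$ of codimension $\geq 3$ with the following property. The set $\Sigma := \mathrm{Sing}(X) - Z$ is empty or a manifold of dimension $d - 2$. Near each of its points, $Y \to X$ is the product of the minimal resolution of a rational double point with a polydisc $T$. Put
$$\X^{\circ} := \X - Z, \quad \Y^{\circ} := \Y - \pi^{-1}(Z), \quad Y^{\circ} := Y \cap \Y^{\circ}.$$
By semismallness $\pi^{-1}(Z)$ contains no divisor of $Y$. Therefore
\begin{equation}
\mathrm{Codim}_{\X}Z \geq 4, \qquad \mathrm{Codim}_{\Y}\,\pi^{-1}(Z) \geq 3.
\end{equation}
We shall often use Scheja's theorem [Sc]: on a Cohen-Macaulay space, removing an analytic subset of codimension $\geq q + 2$ does not change $H^q$ of a vector bundle.
\vspace{0.2cm}

{\bf 2}. In this section we describe $f$ along $\Sigma$.
\vspace{0.2cm}

{\bf Theorem 1}. {\em There are a semisimple Lie algebra $\g$, a map $c: (B, 0) \to (\fc, 0)$, a lift $h: (B', 0) \to (\h, 0)$ of $c$ with regular values on $\Delta - \{0\}$, and reduced divisors $E_1, ..., E_r$ of $Y$ with the following property. Every point of $\X^{\circ}$ has a neighbourhood $U \subset M$ with a map $\phi_U: U \to \g$ such that}

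(i) {\em $\chi \circ \phi_U = c \circ f$, and the induced map $G \times U \to \g \times_{\fc} B$ is smooth;}

(ii) {\em over $U$, the resolution $\tilde{M} \to M \times_B B'$ is the pull-back of $\tilde{\g} \to \g \times_{\fc} \h$ by $(\phi_U, h)$, and $E_i$ is the pull-back of $D_i$.}
\vspace{0.2cm}

We call such a map $\phi_U$ a {\em model}. By (i), its values are regular exactly where $f$ is smooth.

(2.1) In (2.1)--(2.3) the algebra $\g$ is simple of type ADE and $e$ is subregular. Then $S \to \fc$ is the semiuniversal deformation of the rational double point $S_0$. We recall four facts about it. In (a), resolutions are minimal on the fibres.

(a) For a map $c$ from a reduced germ to $(\fc, 0)$, the simultaneous resolutions of the induced family over this germ correspond bijectively to the lifts of $c$ to $\h$, by pulling back $\tilde{S}$ ([Br], [Ar 2], [Pi]).

(b) The Kostant-Kirillov form $\omega$ generates the relative canonical bundle of $S \to \fc$. Identify $H^2(\tilde{S}_v, \C) = H^2(\tilde{S}_0, \C)$ with $\h$ so that the simple roots are the integrals over the exceptional curves. After a constant rescaling of $\omega$, its class on $\tilde{S}_v$ is $v$ ([Yd]).

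(c) Every vector field on $\fc$ tangent to the discriminant lifts to $S$ ([Lo 2], Chapter 6).

(d) Let $\Gamma \ne 1$ be a group of diagram automorphisms, and assume that $\g$ is not of type $A_{2n}$. Let $\g_{\Gamma}$ be of type $G_2$ if $3$ divides $|\Gamma|$. Otherwise let it be of type $B_n$, $C_n$, $F_4$ for $\g$ of type $A_{2n-1}$, $D_{n+1}$, $E_6$ respectively. Restrict $\tilde{S}$ to $\h^{\Gamma}$, and restrict $S$ to the image of $\h^{\Gamma}$, which is a submanifold of $\fc$. The result is the subregular slice of $\g_{\Gamma}$ with its Grothendieck resolution. The exceptional curves of a given type $i$ for $\g_{\Gamma}$ form one $\Gamma$-orbit ([Sl], 6.3, 8.7 and 8.8). We put $\g_{\Gamma} := \g$ when $\Gamma = 1$.
\vspace{0.2cm}

(2.2) {\bf Lemma}. {\em Near a point $z \in \Sigma$ there are compatible isomorphisms
$$M \cong (S \times_{\fc} B) \times T, \qquad \tilde{M} \cong (\tilde{S} \times_{\h} B') \times T$$
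over $B$ and $B'$, for some $c: B \to \fc$ and some lift $h: B' \to \h$.}

{\em Proof}. Extend the projection $X \cong S_0 \times T \to T$ to a map $\tau: M \to T$ near $z$. Then $(f, \tau)$ is a deformation of $S_0$. Since $Y \to T$ is smooth, so is $\tilde{M} \to B' \times T$ near $\pi^{-1}(z)$. It is therefore a simultaneous resolution of $(f, \tau)$. In particular the fibre of $(f, \tau)$ over $(b, \tau)$ is smooth whenever $b \notin D$.

The differential $df_z$ has corank one. In suitable coordinates we have
$$f(w, b_1, \tau) = (F(w, b_1, \tau), b_1), \qquad w \in \C^3,$$
and $F$ is an unfolding of a simple function germ. It is induced from the semiuniversal unfolding for right equivalence by a map $\lambda(b_1, \tau)$. For general $b_1$ the set $D \cap (\C \times \{b_1\})$ is finite. It contains the critical values of $F(\cdot, b_1, \tau)$, so these do not depend on $\tau$. The Lyashko-Looijenga map, which sends a parameter of the semiuniversal unfolding to its critical values, is finite ([Lo 1]). Hence $\lambda$ does not depend on $\tau$. This gives the first isomorphism.

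By (a) the resolution corresponds to a lift $B' \times T \to \h$ of $c$. As $\h \to \fc$ is finite, the lift does not depend on $\tau$ either. Q.E.D.
\vspace{0.2cm}

Note that $h(b')$ is regular when $b'$ does not lie over $D$.

(2.3) Fix a connected component $\Sigma_j$ of $\Sigma$ and a point $z$ on it. The isomorphisms of (2.2) label the curves in $\pi^{-1}(z)$ by simple roots. Their monodromy along $\Sigma_j$ is a group $\Gamma$ of diagram automorphisms. By translations in $T$ we can carry the isomorphisms of (2.2) along any path in $\Sigma_j$, keeping $c$ and $h$ fixed and transporting the labels.
\vspace{0.2cm}

{\bf Lemma}. {\em One can choose $c$ and $h$, with the same labels, so that $h$ takes values in $\h^{\Gamma}$.}

{\em Proof}. Put $\mathcal{S} := S \times_{\fc} B$. A loop with monodromy $\gamma \in \Gamma$ gives an automorphism of the germ $\mathcal{S} \times T$ over $B$. It preserves $\Sigma_j = \{(e, 0)\} \times T$. So its restriction to $\mathcal{S} \times \{0\}$, followed by the projection, is an automorphism $\psi_{\gamma}$ of $\mathcal{S}$ over $B$. This automorphism lifts to $\tilde{S} \times_{\h} B'$ and permutes the exceptional curves by $\gamma$.

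Write $\psi_{\gamma}^*\omega = u_{\gamma}\omega$ and extend $u_{\gamma}$ to a function on $S \times B$. For small $v \in \h$ and $b \in B$ define
$$\Pi^{\gamma}_b(v) := [u_{\gamma}(\cdot, b)\,\omega] \in H^2(\tilde{S}_v, \C) = \h.$$
This is holomorphic in $(v, b)$. For regular $v$ and $w \in W$, the identification $\tilde{S}_v = \tilde{S}_{wv}$ acts on cohomology by $w$, by (b). Hence $\Pi^{\gamma}_b$ is $W$-equivariant. If $b' \in B'$ lies over $b$, then (b) also gives
\begin{equation}
\Pi^{\gamma}_b(h(b')) = \gamma^{-1}h(b').
\end{equation}

We claim that the derivative of $\Pi^{\gamma}_0$ at $0$ is the identity. By Schur's lemma it is a scalar. Let $\theta$ be the highest root. An equivariant map preserves the wall $\theta = 0$, so $\theta(\Pi^{\gamma}_b(v)) = \zeta(v, b)\theta(v)$ with $\zeta$ holomorphic. The scalar is $\zeta(0, 0)$. Now $\theta$ is $\gamma$-invariant and $\theta \circ h$ is not identically zero. Thus (2) gives $\zeta(h(b'), b) = 1$, and the claim follows.

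It follows that
$$\Pi_{s,b} := (1 - s)\,id + \frac{s}{|\Gamma|}\sum_{\gamma \in \Gamma}\Pi^{\gamma}_b \qquad (0 \le s \le 1)$$
is a family of $W$-equivariant automorphisms of $(\h, 0)$. It induces automorphisms $\bar{\Pi}_{s,b}$ of $(\fc, 0)$, whose velocity field is tangent to the discriminant. Lift this field to $S$ by (c), with $(s, b)$ as parameters. The lift vanishes at $e$, because it is tangent to $S_0$ and $e$ is an isolated singular point. Integrating it we get automorphisms of $(S, e)$ covering $\bar{\Pi}_{s,b}$.

These identify $\mathcal{S}$ with the family induced by $c_s(b) := \bar{\Pi}_{s,b}(c(b))$. By (a) the given resolution corresponds to a lift of $c_s$ which is continuous in $s$ and equals $h$ at $s = 0$. This lift is $h_s(b') := \Pi_{s,b}(h(b'))$, and the labels do not change. By (2), $h_1$ is the $\Gamma$-average of $h$. Q.E.D.
\vspace{0.2cm}

(2.4) {\em Proof of Theorem 1}. The case of $A_{2n}$ with $\Gamma \ne 1$ does not occur. Indeed, by (2.3), $\mathcal{S}$ would be given by an equation
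$$w_1w_2 = w_3\,(w_3^{2n} + a_1(b)w_3^{2n-2} + ... + a_n(b)), \qquad a_i(0) = 0.$$
This is singular at the origin, whereas $M$ is smooth.

Thus (d) attaches to each $\Sigma_j$ a simple Lie algebra $\g_j := \g_{\Gamma}$ and maps $c_j$, $h_j$. Near every point of $\Sigma_j$ we have isomorphisms as in (2.2), with the subregular slice of $\g_j$. Let $\phi_j$ be the resulting local map to $\g_j$. A simple root $\alpha_i$ of $\g_j$ is a $\Gamma$-orbit of labels. The curves with these labels sweep out a well-defined divisor over $\Sigma_j$. Let $E_i$ be its closure in $Y$.

Put $\g := \oplus\, \g_j$, $c := (c_j)$ and $h := (h_j)$. Near a point of $\Sigma_j$, let $\phi_U$ have $j$-th component $\phi_j$ and other components $\kappa \circ c_l \circ f$. Near a point where $f$ is smooth, put $\phi_U := \kappa \circ c \circ f$. Then (i) and (ii) follow from (1.1). Q.E.D.
\vspace{0.2cm}

{\bf 3}. We next glue the models.

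(3.1) By a {\em pair} on an open subset of $\X^{\circ}$ we mean a principal $G$-bundle $P$ with a section $\phi$ of $\ad\, P$, locally isomorphic to the restriction of a model.

A pair determines a Borel reduction of $\pi^*P$. Where $t \ne 0$ it is the unique Borel subalgebra containing $\phi$ in which $\phi$ has class $h(t)$, and it extends by (ii). Hence a pair defines line bundles $\mathcal{L}_i(\phi)$, whose restrictions to $Y$ have sections $s_i(\phi)$ with divisor $E_i$.

Since $\X$ and $X$ have rational singularities, the exponential sequence shows the following. For $z \in X$, germs of line bundles along $\pi^{-1}(z)$, either on $\Y$ or on $Y$, are classified by $H^2(\pi^{-1}(z), \mathbf{Z})$. After shrinking we can therefore extend $\0_Y(E_i)$ to a line bundle $L_i$ on $\Y$. A {\em framing} of a pair is a collection of isomorphisms $\iota_i: \mathcal{L}_i(\phi) \cong L_i$ which carry $s_i(\phi)$ to the canonical section of $\0_Y(E_i)$.
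\vspace{0.2cm}

{\bf Proposition}. {\em There is a framed pair on $\X^{\circ}$.}

{\em Proof}. Where $t \ne 0$ the centralizer of $\phi$ is a maximal torus. As $G$ is adjoint, it acts simply transitively on the framings. So framed pairs have no nontrivial automorphisms, and their isomorphism classes form a sheaf $\mathcal{G}$ on $\X^{\circ}$. Its stalks outside $X$ are points.

The stalks on $X$ are nonempty. In fact, for a model, $\mathcal{L}_i(\phi)$ and $L_i$ agree on $Y$, so they are isomorphic near $\pi^{-1}(z)$. Since $\pi_*\0_Y = \0_X$, the isomorphism can be adjusted on $Y$ by a unit of $\0_{\X}$.

A section $\eta$ of $\h \otimes t\0_{\X}$ acts on $\mathcal{G}$ by $\iota_i \mapsto e^{\alpha_i(\eta)}\iota_i$. Let $z$ be a smooth point of $X$. By (1.1) any two pairs are isomorphic near $z$, and two framings differ by units which are $1$ on $X$. So the action on $\mathcal{G}_z$ is transitive.

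Let us find the stabilizer. The centralizers of $\phi$ form a smooth family of commutative groups, whose fibre at $z$ is a vector group. Hence the germs at $z$ of automorphisms of the pair are the elements $\exp(\sum a_l\nabla\chi_l(\phi))$ with $a_l \in \0_{\X, z}$. Such an automorphism acts on $\mathcal{L}_i(\phi)$ by $\exp\alpha_i(\sum a_l\nabla\chi_l(h(t)))$. Consequently, outside $\Sigma$, the sheaf $\mathcal{G}$ is a torsor under
$$Q := (\h \otimes t\0_{\X})\Big/\sum_l \0_{\X}\cdot\nabla\chi_l(h(t)).$$

As $h(t)$ is regular for $t \ne 0$, the sheaf $Q$ is the pull-back of an $\0_{\Delta}$-module of finite length supported at $0$. So it is a successive extension of copies of $\0_X$. In particular its sections extend uniquely across $\Sigma$. Isomorphisms of framed pairs also extend across $\Sigma$, because $\X$ is normal and $G$ is affine. Therefore $\mathcal{G}$ is a $Q$-torsor on the whole of $\X^{\circ}$.

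Finally $H^1(X - Z, \0_X) = 0$, because $\mathrm{Codim}_XZ \geq 3$. Hence $H^1(\X^{\circ}, Q) = 0$ and $\mathcal{G}$ has a global section. Q.E.D.
\vspace{0.2cm}

(3.2) Fix a framed pair $(P_0, \phi_0)$ on $\X^{\circ}$. Let $I \subset \0_M$ be the ideal of $\X$, and let $\X^{\circ}_n$ be the thickening of $\X^{\circ}$ defined by $I^{n+1}$. Each $I^n/I^{n+1}$ is a free $\0_{\X}$-module.
\vspace{0.2cm}

{\bf Proposition}. {\em The pair $(P_0, \phi_0)$ extends to a compatible system $(P_n, \phi_n)$ on the spaces $\X^{\circ}_n$ with $\chi(\phi_n) = c \circ f$.}

{\em Proof}. Consider the following complex of vector bundles on $\X^{\circ}$:
$$0 \to \0^{r} \xrightarrow{\nabla\chi(\phi_0)} \ad\, P_0 \xrightarrow{[\,\cdot\,,\, \phi_0]} \ad\, P_0 \xrightarrow{d\chi} \0^{r}.$$
It is split exact outside $\Sigma$, which has codimension $3$ in the Cohen-Macaulay space $\X^{\circ}$. So it is exact by the Buchsbaum-Eisenbud criterion ([BH], 1.4).

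Assume that $(P_{n-1}, \phi_{n-1})$ has been constructed and is locally the restriction of a model. Then extensions to $\X^{\circ}_n$ exist locally. Two of them differ locally by a section of $\mathrm{Ker}(d\chi) \otimes I^n/I^{n+1}$. By exactness they are locally isomorphic, and the sheaf of automorphisms of an extension is $\0^r \otimes I^n/I^{n+1}$. The obstruction to a global extension thus lies in $H^2(\X^{\circ}, \0^r \otimes I^n/I^{n+1})$, which vanishes by (1). The extension is again locally the restriction of a model. Q.E.D.
\vspace{0.2cm}

{\bf 4}. We need three lemmas from local algebra. All rings in this section are complete noetherian local $\C$-algebras with residue field $\C$. The first lemma is the criterion of Horrocks type mentioned in the Introduction.
\vspace{0.2cm}

(4.1) {\bf Lemma}. {\em Let $R \to R'$ be a local homomorphism with $R$ regular, and let $V$ be a finitely generated $R$-module. Let $\fa \subset R'$ be an ideal with $\mathrm{depth}_{\fa}R' \geq 3$, and let $U \subset \Spec\, R'$ be the complement of its zero set. Assume that $V$ is free at each point of the image of $U$, and that its pull-back to $U$ is a trivial bundle. Then $V^*$ is free.}

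{\em Proof}. Replacing $R$ by a power series ring over it, we may assume that $R \to R'$ is surjective. Let $m$ be the rank of $V$. The assumption on the depth gives
$$\mathrm{Hom}_R(V, R') = H^0(U, \0)^m = R'^m, \qquad \mathrm{Ext}^1_R(V, R') \subset H^1(U, \0)^m = 0.$$
Take a free resolution $F_{\bullet}$ of $V$. Let $K$ be the complex $F_0^* \to F_1^* \to F_2^*$ and put $C := H^2(K)$. There is an exact sequence
$$\mathrm{Tor}_2(C, R') \to H^1(K) \otimes R' \to \mathrm{Ext}^1_R(V, R') \to \mathrm{Tor}_1(C, R') \to 0.$$
So $\mathrm{Tor}_1(C, R') = 0$. Auslander's theorem [Au] says that, for finitely generated modules over $R$, the vanishing of one Tor implies that of all higher ones. It follows that $H^1(K) = 0$, and that
$$0 \to V^* \to F_0^* \to F_1^* \to F_2^* \to C \to 0$$
remains exact after tensoring with $R'$. Hence $V^* \otimes R' \cong R'^m$. The module $V^*$ has rank $m$ and is generated by $m$ elements, so it is free. Q.E.D.
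\vspace{0.2cm}

The second lemma is a case of Grothendieck's algebraization theory (cf.\ [Gr], Exp.\ IX). We include a proof.
\vspace{0.2cm}

(4.2) {\bf Lemma}. {\em Let $R$ be regular and let $I \subset R$ be generated by a regular sequence. Let $Z \subset \Spec(R/I)$ be closed of codimension $\geq 3$, and put $U_n := \Spec(R/I^{n+1}) - Z$. Then every compatible system of vector bundles $\V_n$ on $U_n$ is induced by a finitely generated $R$-module $V$, which is free at each point of $U_0$.}

{\em Proof}. By the finiteness theorem ([Gr], Exp.\ VIII), $H^1(\V_0)$ is finitely generated. So it is killed by a power of the ideal $\fa$ of $Z$. The images of the boundary maps
$$H^0(\V_{n-1}) \to H^1(\V_0) \otimes I^n/I^{n+1}$$
form a graded submodule of $H^1(\V_0) \otimes \mathrm{gr}_IR$. It is generated in degrees $\le l$ for some $l$. Hence, for $n > l$, a section of $\V_{n-1}$ lifts to $\V_n$ after a correction which vanishes modulo $I^{n-l}$. So a section of $\V_0$ which lifts to $\V_l$ lifts to the formal bundle $\hat{\V} := \varprojlim \V_n$.

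For large $q$ this applies to all sections in $\fa^qH^0(\V_0)$. They generate $\V_0$, since $U_0$ is quasi-affine. Thus $\hat{\V}$ is a quotient of a trivial formal bundle. The same argument for the kernel gives a presentation $\hat{\0}^a \to \hat{\0}^b \to \hat{\V} \to 0$. As $\varprojlim H^0(U_n, \0) = R$, the first map is a matrix over $R$. Let $V$ be its cokernel. It induces the $\V_n$, and it is free along $U_0$ by the local criterion of flatness. Q.E.D.
\vspace{0.2cm}

(4.3) {\bf Lemma}. {\em Let $R_0 \subset R$ be a finite extension of normal domains. Assume that $R_0$ is a complete intersection and is regular in codimension $2$, and that $R$ is Cohen-Macaulay. If the $R$-dual of $V := R \otimes_{R_0} R$ is free over $R$, then $R$ is free over $R_0$.}

{\em Proof}. Let $R_1$ be the normalization of $R$ in a Galois closure over $R_0$, with group $H$. Put $E := \mathrm{Hom}_{R_0}(R, R_1)$. The module $R$ is locally free on the regular locus $U$ of $R_0$. Hence the reflexive $R_1$-module $E$ agrees with $V^* \otimes_R R_1$ over $U$, and so it is free. Choose an $H$-stable complement $\rho$ of $\mathfrak{m}_{R_1}E$ in $E$. Then $E = R_1 \otimes_{\C} \rho$.

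At a point of $\Spec\, R_1$ over $U$, the inertia group acts trivially on the fibre of $E$, and hence on $\rho$. By the purity theorem for complete intersections ([Gr], Exp.\ X, 3.4), $U$ is simply connected. So these inertia groups generate $H$, and $\rho$ is trivial. Thus $E^H = \mathrm{Hom}_{R_0}(R, R_0)$ is free. Since $R$ is reflexive over $R_0$, it is free too. Q.E.D.
\vspace{0.2cm}

{\bf 5}. We now extend the pair $(P_0, \phi_0)$ over $Z$.

Put $\V_n := \ad\, P_n$. The Borel reduction gives a complete flag of subbundles of $\pi^*\V_0$ on $\Y^{\circ}$, one member of which is the bundle of Borel subalgebras. By the framing, the successive quotients are products of powers of the $L_i$, so they extend to $\Y$. By (1) the extension classes extend as well. Hence $\pi^*\V_0$ extends, together with its flag, to a vector bundle $\mathcal{E}$ on $\Y$.

Let $j: \X^{\circ} \to \X$ be the inclusion. By (1) and $R\pi_*\0_{\Y} = \0_{\X}$ we have
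$$j_*\V_0 = \pi_*\mathcal{E}, \qquad R^1j_*\V_0 = R^1\pi_*\mathcal{E}.$$
These sheaves are coherent. By induction all $j_*\V_n$ are coherent. Put $R := \hat{\0}_{M,x}$. The completed stalks of the $j_*\V_n$ at $x$ form a system as in (4.2). Let $V$ be an $R$-module inducing it.

Choose $y \in \pi^{-1}(x)$ and put $R' := \hat{\0}_{\Y, y}$. Outside $\pi^{-1}(Z)$ the pull-back of $V$ to $\Spec\, R'$ is $\mathcal{E}$, which is trivial near $y$. By (1) and (4.1), $V^*$ is free. Therefore the reflexive sheaf $j_*\V_0$ is free at $x$.

After shrinking, $\V_0$ is trivial, and $P_0$ is given by a map from $\X^{\circ}$ to $GL(\g)/G$. The target is affine, so this map extends to $\X$. Shrinking again, we may assume that $P_0$ is trivial. Since $H^1(\X^{\circ}, \0) = 0$, the $P_n$ can be trivialized compatibly. The sections $\phi_n$ then extend across $Z$, and they give a formal solution of
$$\chi \circ \phi = c \circ f.$$
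Write it as $\phi^0 + \sum g_l\psi_l$, where $\phi^0$ is a holomorphic extension of $\phi_0$ and the $g_l$ generate $I$. Artin's approximation theorem [Ar 1], applied to the unknowns $\psi_l$, gives a convergent solution $\phi$ with $\phi\vert_{\X} = \phi_0$.

Moreover $\mathcal{E} = \g \otimes \0_{\Y}$, and its subbundle of Borel subalgebras defines a morphism $\Y \to \mathcal{B}$. We have obtained the following.
\vspace{0.2cm}

{\bf Theorem 2}. {\em There is a holomorphic map $\phi: M \to \g$ with $\chi \circ \phi = c \circ f$, whose restriction to $\X^{\circ}$ is locally conjugate to that of a model. It lifts to a morphism $\mu: \Y \to \tilde{\g}$ over $h$, and $\Y^{\circ}$ is the pull-back of $\tilde{\g}$ to $\X^{\circ}$.}
\vspace{0.2cm}

We can now state the main result.
\vspace{0.2cm}

{\bf Main Theorem}. {\em Let $f: M \to B$ be a flat morphism of complex manifolds with a simultaneous resolution $\tilde{M} \to B'$. Let $x \in M$, and let $0 \in B'$ lie over $0 = f(x)$. Then there are a semisimple complex Lie algebra $\g$, a Slodowy slice $S$ at a nilpotent element $e$, an integer $k \geq 0$, a map $c: (B, 0) \to (\h/W, 0)$ and a lift $h: (B', 0) \to (\h, 0)$ of $c$, such that
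$$(M, x) \cong \bigl((S \times_{\h/W} B) \times \C^k,\ (e, 0, 0)\bigr)$$
over $B$. Under this isomorphism $\tilde{M}$ becomes $(\tilde{S} \times_{\h} B') \times \C^k$.}
\vspace{0.2cm}

Conversely, every map $c$ transversal to $S \to \h/W$ at $e$ gives a flat morphism of manifolds with a simultaneous resolution.
\vspace{0.2cm}

{\bf 6}. In this section we deduce the Main Theorem from Theorem 2.

Put $e := \phi(x)$. It is nilpotent, and we let $S$ be its Slodowy slice. Since $G \times S \to \g$ is smooth, we may conjugate $\phi$ by a holomorphic map $M \to G$ and assume that $\phi(M) \subset S$. Put
$$S_B := S \times_{\fc} B, \qquad \Phi := (\phi, f): M \to S_B.$$
We have to prove that $S_B$ is smooth and that $\Phi$ is a submersion.

The space $S_B$ is a complete intersection, flat over $B$. Its fibres are normal and its general fibre is smooth, so it is regular in codimension $2$. By (i) of Theorem 1, $\g \times_{\fc} B$ is smooth at the image of each point of $\X^{\circ}$. As $G \times S_B \to \g \times_{\fc} B$ is smooth, we get
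\begin{equation}
\Phi(\X^{\circ}) \subset (S_B)_{reg}.
\end{equation}
Put $\tilde{S}_{\Delta} := \tilde{S} \times_{\h} \Delta$ and $\Y' := M \times_{S_B} \tilde{S}_{\Delta}$. Then $\mu$ gives a proper morphism $\nu: \Y \to \Y'$ over $\X$, which is an isomorphism over $\X^{\circ}$.
\vspace{0.2cm}

(6.1) {\bf Lemma}. {\em The map $\nu$ is surjective.}

{\em Proof}. Let $z \in X$ and $v := \phi(z)$. We must show that the image $F$ of $\pi^{-1}(z)$ in $\mathcal{B}_v$ is the whole of $\mathcal{B}_v$.

Any two points of $\mathcal{B}_v$ are joined by a chain of lines of various types $i$ lying in $\mathcal{B}_v$ (cf.\ [St]). Indeed, a reduced word for their relative position determines a unique chain of lines joining them. The unipotent element $\exp v$ fixes the vertices of this chain, so it fixes each line pointwise. It is therefore enough to show that $F$ contains every such line which it meets.

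Let $y \in \pi^{-1}(z)$, and assume that the line of type $i$ through $\mu(y)$ lies in $\mathcal{B}_v$. Then $y$ lies on the divisor $\mu^*D_i$ of $Y$. Since $Y - Y^{\circ}$ contains no divisor, $y$ is a limit of points $y_n \in Y^{\circ} \cap \mu^*D_i$. As $\nu$ is an isomorphism over $\X^{\circ}$, the line of type $i$ through $\mu(y_n)$ lies in the image of $\pi^{-1}(\pi(y_n))$. By the properness of $\pi$ the limit line lies in $F$. Q.E.D.
\vspace{0.2cm}

(6.2) {\bf Proposition}. {\em The space $S_B$ is smooth and $\Phi$ is flat.}

{\em Proof}. By (6.1), the fibres of $\pi$ over $\Phi^{-1}(e, 0)$ have dimension at least $\dim \mathcal{B}_e = \frac{1}{2}\dim S_0$. Semismallness gives
$$\dim \Phi^{-1}(e, 0) \le k := d - \dim S_0 = \dim M - \dim S_B.$$
So we can add $k$ functions to $\Phi$ and get a finite surjective map $\Psi: M \to \Omega$, where $\Omega$ is a neighbourhood of the base point in $S_B \times \C^k$. It is flat over $\Omega_{reg}$. Let $\tilde{\Omega}$ be the inverse image of $\Omega$ in the manifold $\tilde{S}_{\Delta} \times \C^k$. Then $\Y' = M \times_{\Omega} \tilde{\Omega}$.

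Let $\Y \to \bar{\Y} \to \Y'$ be the Stein factorization of $\nu$. Since $K_{\Y}$ is trivial, $\bar{\Y}$ has rational singularities and is Cohen-Macaulay. It is finite over the manifold $\tilde{\Omega}$, which has the same dimension. Hence the direct image $\mathcal{A}$ of $\0_{\bar{\Y}}$ is a vector bundle on $\tilde{\Omega}$.

Over $\Omega_{reg}$ the space $\Y'$ is finite and flat over $\tilde{\Omega}$, so it is Cohen-Macaulay there. By (1) and (6.1) it is smooth outside codimension $3$. Hence it is normal and coincides with $\bar{\Y}$ over $\Omega_{reg}$. In other words, $\mathcal{A}$ is the pull-back of $\Psi_*\0_M$ there.

By (3), the sheaf $\Psi^*\Psi_*\0_M$ is locally free at each point of $\X^{\circ}$. Its pull-back to $\Y^{\circ}$ extends to a vector bundle on $\Y$, namely to the pull-back of $\mathcal{A}$. Let $R_0$ be the completed local ring of $\Omega$ at $\Psi(x)$. Take $R$ and $R'$ as in {\bf 5}, and apply (4.1) to $V := R \otimes_{R_0} R$. We find that $V^*$ is free. By (4.3), $R$ is free over $R_0$. Since $R$ is regular, so is $R_0$. Q.E.D.
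\vspace{0.2cm}

(6.3) {\bf Lemma}. {\em The map $\nu$ is an isomorphism.}

{\em Proof}. By (6.2), $\Y'$ is a local complete intersection. It is smooth outside codimension $3$, hence normal. Locally let it be defined by a regular sequence of length $q$ in a manifold $A$. The complex
$$0 \to \0_{\Y}^q \to \nu^*\Omega^1_A \to \Omega^1_{\Y} \to 0$$
is exact on $\Y^{\circ}$. By (1) and the Buchsbaum-Eisenbud criterion it is a resolution of $\Omega^1_{\Y/\Y'}$. A nonzero sheaf of projective dimension $\le 2$ cannot be supported in codimension $\geq 3$. So $\Omega^1_{\Y/\Y'} = 0$. Thus $\nu$ is finite and bimeromorphic, and its target is normal. Q.E.D.
\vspace{0.2cm}

(6.4) {\bf Proposition}. {\em The map $\Phi$ is a submersion at $x$.}

{\em Proof}. By (6.3) the fibre product $M \times_{S_B} \tilde{S}_0$ is $Y$, which is smooth of the expected dimension $d$. Hence, for every $\fb \in \mathcal{B}_e$, the images of $T_xM$ and $T_{(e, \fb)}\tilde{S}_0$ span $T_{(e,0)}S_B$.

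Let $\lambda$ be a linear form on $T_{(e,0)}S_B$ which kills the image of $T_xM$. Extend it to $T_eS \oplus T_0B$. Since $\g = T_eS \oplus [\g, e]$, its restriction to $T_eS$ is the Killing pairing with an element $\xi$ which commutes with $e$. Choose a Borel subalgebra $\fb$ containing both $e$ and $\xi$. The image of $T_{(e, \fb)}\tilde{N}$ in $\g$ is $[\g, e] + \fn$, which is orthogonal to $\xi$. So $\lambda$ also kills the image of $T_{(e, \fb)}\tilde{S}_0$, and $\lambda = 0$. Q.E.D.
\vspace{0.2cm}

This proves the assertion of the Main Theorem about $M$.

(6.5) It remains to identify the resolution over the whole of $B'$. Let $\tilde{M}'$ be the pull-back of $\tilde{S} \times_{\h} B'$ by $\Phi$. It is a projective simultaneous resolution, and by (6.3) it coincides with $\tilde{M}$ over $\Delta$.

Near a point of $\Sigma$, both are simultaneous resolutions of the family of surfaces $(f, \tau)$ of (2.2). By (2.1)(a) they correspond to two lifts defined on $B' \times T$. These lifts agree on $\Delta \times T$, where their general values are regular. So they agree everywhere. Thus the bimeromorphic map $\tilde{M} \dashrightarrow \tilde{M}'$ is an isomorphism near $Y^{\circ}$, and is the identity on $Y^{\circ}$.

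Take any map from a disc to $(B', 0)$ such that the image of the punctured disc in $B$ avoids $D$. Over this disc we get a bimeromorphic map of manifolds $\Y_1 \dashrightarrow \Y'_1$, which is an isomorphism outside $\pi^{-1}(Z)$. A relatively ample line bundle on $\Y'_1$ is transformed into a line bundle on $\Y_1$ with the same restriction to $Y$. The transform is therefore relatively ample, and $\Y_1 \cong \Y'_1$.

Now consider the closure of the graph of $\tilde{M} \dashrightarrow \tilde{M}'$. By the curve selection lemma and the above, its fibre over $x$ lies in the diagonal of $Y$. So its two projections are finite and bimeromorphic near this fibre. Their targets are normal, hence $\tilde{M} \cong \tilde{M}'$. This completes the proof of the Main Theorem.
\vspace{0.2cm}

{\bf 7}. We draw some consequences. The variety $S_0$ is a conical symplectic variety (cf.\ [LNS]), so the first one is immediate.
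\vspace{0.2cm}

{\bf Corollary 1}. {\em Let $f$ be a flat morphism of complex manifolds with a simultaneous resolution. Then each fibre is locally the product of a conical symplectic variety and a manifold. In even relative dimension the fibres have symplectic singularities. The simultaneous resolution is locally projective over $M$.}
\vspace{0.2cm}

{\bf Corollary 2}. {\em Let $f: (\C^m, 0) \to (\C, 0)$ be a holomorphic germ with a critical point at $0$, not necessarily isolated. Then $f$ has a simultaneous resolution if and only if, in suitable coordinates, it is one of the following polynomials in some of the variables:}

(i) {\em the equation of a rational double point, in three variables;}

(ii) {\em $a^2x + 2aby + b^2z + (xz - y^2)^n$ with $n \geq 2$, in five variables;}

(iii) {\em the equation of $S_0$ for the minimal orbit of $G_2$, in seven variables (it is written out in the introduction of} [LNS]{\em ).}

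{\em Proof}. If $F$ is quasihomogeneous and $u$ is a unit, then $uF$ is transformed into $F$ by a change of coordinates. So by the Main Theorem $f$ is the equation of some $S_0$ which is a singular hypersurface. This means that $d\chi_e$ has corank one. Conversely, in that case a line $B \subset \fc$ complementary to the image of $d\chi_e$ gives such a function.

It remains to find these $e$. The corank is additive over the simple factors, so we may assume that $\g$ is simple. We use the tables of [CM].

In type $A_n$ the gradients at $e$ are $e, e^2, ..., e^n$, and corank one means that $e$ is subregular. In types $B_n$ $(n \geq 3)$ and $C_n$ $(n \geq 2)$ they are $e, e^3, ..., e^{2n-1}$, so we need $e^{2n-3} \ne 0$. This leaves the subregular orbits and the orbit $[2n-2, 1, 1]$ of $C_n$.

In type $D_n$ the gradients are $e, e^3, ..., e^{2n-3}$ and the gradient of the Pfaffian. A non-regular $e$ has $e^{2n-3} = 0$, so we need $e^{2n-5} \ne 0$ and $\dim \mathrm{Ker}\, e = 2$. This leaves the subregular orbit and the orbits $[4, 4]$ of $D_4$. The latter are excluded, since triality carries them to $[5, 1, 1, 1]$.

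For $F_4$, $E_6$, $E_7$, $E_8$, every orbit smaller than the subregular one lies in the closure of $F_4(a_2)$, $D_5$, $E_7(a_2)$, $E_8(a_2)$ respectively. For these four orbits the largest weight of the associated $sl_2$ on $\g$ is $10$, $14$, $22$, $38$. The vector $\nabla\chi_i(e)$ has weight $2(\deg \chi_i - 1)$. The two largest such numbers are $(14, 22)$, $(16, 22)$, $(26, 34)$, $(46, 58)$. So the corank is at least $2$ on these closures.

For $G_2$ every nonzero non-regular $e$ has corank one. By [LNS] (see also [Yg]), the orbit $[2n-2, 1, 1]$ gives (ii), and the $8$-dimensional orbit of $G_2$ gives (ii) with $n = 3$. Q.E.D.
\vspace{0.2cm}

The theorem can also be applied to the question raised in [LNSV].
\vspace{0.2cm}

{\bf Corollary 3}. {\em Let $X = \{F = 0\} \subset \C^{2n+1}$ be a singular conical symplectic variety. Then the germ $(X, 0)$ is defined by one of the polynomials in Corollary 2.}

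{\em Proof}. The proof of [Na 1, Theorem 1] does not use the values of the weights, and it shows that $X$ has a projective crepant resolution. By [Na 2, Theorem 5.5] the universal Poisson deformation of $X$ has a smooth base and a simultaneous resolution. By the Main Theorem and the proof of Corollary 2, it suffices to show that its total space is smooth at $0$. For this we need a first order Poisson deformation $F + \epsilon F_1$ with $F_1(0) \ne 0$.

By [Be, Proposition 1.4] and [Ka], $X$ has a symplectic leaf $\Sigma$ of codimension $2$, and $\bar{\Sigma} - \Sigma$ has codimension $\geq 2$ in $\bar{\Sigma}$. The classes of local first order Poisson deformations form a local system $\mathcal{H} \subset T^1_X$ along $\Sigma$. Its fibre is the space $T^1$ of the transversal surface, and its monodromy is finite. Every global section of $\mathcal{H}$ comes from a Poisson deformation of $X$ ([Na 2], (1.5), (4.2) and the proof of Theorem 5.1).

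The image of $\mathcal{H}$ in $T^1_X \otimes \0_{\Sigma} = \0_{\Sigma}$ is locally spanned over $\C$ by one nowhere vanishing function $g$. A power of $g$ is single-valued and extends to a unit on the normalization of $\bar{\Sigma}$. This normalization is a cone, so $g$ itself is a single-valued unit on it. As the monodromy is finite, $g$ lifts to a global section of $\mathcal{H}$. The corresponding $F_1$ restricts to $g$, hence $F_1(0) \ne 0$. Q.E.D.
\vspace{0.2cm}

{\bf 8}. {\bf Remarks}

(1) The smoothness of $M$ cannot be dropped. The universal Poisson deformation of any conical symplectic variety with a projective crepant resolution has a simultaneous resolution ([Na 2]). The closure of the minimal orbit of $sl(3)$ is such a variety, and it is not a complete intersection.

We have not treated the intermediate case in which the fibres are complete intersections and the total space is singular. Lemma (4.1) is not available there. In particular the theorem of [Na 1] is not reproved here.
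\vspace{0.2cm}

(2) The properties of the fibre found in (1.2) do not suffice. Let $X \subset \C^6$ be the hypersurface of singular symmetric $3 \times 3$ matrices. It has a semismall crepant resolution by a vector bundle over $\mathbf{P}^2$. But the origin is its only triple point, so its equation depends on all six variables. By Corollary 2 the symmetric determinant has no simultaneous resolution.
\vspace{0.2cm}

(3) Xu and Zhuang [XZ] have proved that every symplectic singularity is analytically conical. With their theorem, Corollary 3 holds for all symplectic hypersurface singularities. Their theorem is not used elsewhere in this article.
\vspace{0.3cm}

\begin{center}
{\bf References}
\end{center}

[Ar 1] Artin, M.: On the solutions of analytic equations, Invent. Math. {\bf 5} (1968), 277-291

[Ar 2] Artin, M.: Algebraic construction of Brieskorn's resolutions, J. Algebra {\bf 29} (1974), 330-348

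[Au] Auslander, M.: Modules over unramified regular local rings, Illinois J. Math. {\bf 5} (1961), 631-647

[Be] Beauville, A.: Symplectic singularities, Invent. Math. {\bf 139} (2000), 541-549

[Br] Brieskorn, E.: Singular elements of semi-simple algebraic groups, Actes Congr\`es Intern. Math. (Nice, 1970), Tome 2, 279-284

[BH] Bruns, W., Herzog, J.: Cohen-Macaulay rings, Cambridge Univ. Press, 1993

[CG] Chriss, N., Ginzburg, V.: Representation theory and complex geometry, Birkh\"auser, 1997

[CM] Collingwood, D., McGovern, W.: Nilpotent orbits in semisimple Lie algebras, Van Nostrand Reinhold, 1993

[Di] Dimca, A.: Sheaves in topology, Springer, 2004

[DG] Donagi, R., Gaitsgory, D.: The gerbe of Higgs bundles, Transform. Groups {\bf 7} (2002), 109-153

[Gr] Grothendieck, A.: Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2), North-Holland, 1968

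[Ho] Horrocks, G.: Vector bundles on the punctured spectrum of a local ring, Proc. London Math. Soc. {\bf 14} (1964), 689-713

[Jo] Jothilingam, P.: A note on grade, Nagoya Math. J. {\bf 59} (1975), 149-152

[Ka] Kaledin, D.: Symplectic singularities from the Poisson point of view, J. Reine Angew. Math. {\bf 600} (2006), 135-156

[KM] Koll\'ar, J., Mori, S.: Birational geometry of algebraic varieties, Cambridge Univ. Press, 1998

[Ko] Kostant, B.: Lie group representations on polynomial rings, Amer. J. Math. {\bf 85} (1963), 327-404

[LNS] Lehn, M., Namikawa, Y., Sorger, C.: Slodowy slices and universal Poisson deformations, Compositio Math. {\bf 148} (2012), 121-144

[LNSV] Lehn, M., Namikawa, Y., Sorger, C., van Straten, D.: On symplectic hypersurfaces, Adv. Stud. Pure Math. {\bf 70} (2016), 277-298

[Lo 1] Looijenga, E.: The complement of the bifurcation variety of a simple singularity, Invent. Math. {\bf 23} (1974), 105-116

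[Lo 2] Looijenga, E.: Isolated singular points on complete intersections, London Math. Soc. Lecture Note Ser. {\bf 77}, 1984

[Na 1] Namikawa, Y.: On the structure of homogeneous symplectic varieties of complete intersection, Invent. Math. {\bf 193} (2013), 159-185

[Na 2] Namikawa, Y.: Poisson deformations of affine symplectic varieties, Duke Math. J. {\bf 156} (2011), 51-85

[Na 3] Namikawa, Y.: Poisson deformations of affine symplectic varieties II, Kyoto J. Math. {\bf 50} (2010), 727-752

[Ng] Ng\^o, B.C.: Le lemme fondamental pour les alg\`ebres de Lie, Publ. Math. IHES {\bf 111} (2010), 1-169

[Pi] Pinkham, H.: R\'esolution simultan\'ee de points doubles rationnels, Lecture Notes in Math. {\bf 777} (1980), 179-203

[Re] Reid, M.: Canonical 3-folds, Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers (1979), 273-310

[Sc] Scheja, G.: Riemannsche Hebbarkeitss\"atze f\"ur Cohomologieklassen, Math. Ann. {\bf 144} (1961), 345-360

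[Sl] Slodowy, P.: Simple singularities and simple algebraic groups, Lecture Notes in Math. {\bf 815}, Springer, 1980

[St] Steinberg, R.: Conjugacy classes in algebraic groups, Lecture Notes in Math. {\bf 366}, Springer, 1974

[XZ] Xu, C., Zhuang, Z. (with H. Guenancia): Stable degeneration, non-degenerate forms, and Kaledin's conjecture, arXiv:2606.02401

[Yd] Yamada, H.: Lie group theoretic construction of period mapping, Math. Z. {\bf 220} (1995), 231-255

[Yg] Yamagishi, R.: Four-dimensional conical symplectic hypersurfaces, arXiv:1908.00684

\end{document}
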